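\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\ev}{ev}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{prob}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{remark}{\smallskip\noindent\textbf{Remark}.}{\hfill$\square$\smallskip}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\GV}{\mathbf{GV}}
\renewcommand{\labelenumi}{(\alph{enumi})}
\numberwithin{equation}{section}

\title[Generic vanishing of Koszul cohomology via Wronskians]{Generic vanishing of Koszul cohomology via Wronskians and cuspidal curves}
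\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove vanishing theorems for the syzygies of all orders of a general curve of degree $d$ in $\PP^r$. The linear strand has length less than $r/\lfloor d/r\rfloor$. If the hyperplane bundle $L$ has $h^1(L)\le1$, then property $N_p$ holds for $p\le (r+3)/\lceil d/r\rceil-3$. For such $L$ this determines the Betti table outside two diagonals when $r$ divides $d$, and outside three diagonals whenever $d\ge r^{3/2}$. In several infinite families we obtain the entire table, for instance for the general curve of genus $2r+1$ and degree $3r$.
\end{abstract}

\maketitle

\section{Introduction.}

The subject of this paper is the minimal free resolution of a general curve in projective space. We work over $\mathbb{C}$. For a base point free complete $g^r_d$ $L$ on a smooth curve $X$ of genus $g$, put $V=H^0(X,L)$. The Koszul cohomology group $K_{p,q}(X,L)$ is the middle cohomology of
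$$\wedge^{p+1}V\otimes H^0(L^{q-1})\longrightarrow\wedge^{p}V\otimes H^0(L^{q})\longrightarrow\wedge^{p-1}V\otimes H^0(L^{q+1}).$$
The dimensions $k_{p,q}$ of these groups are the graded Betti numbers of the section ring of $L$. We study the following question of Green \cite{Gr}, which is the starting point of Wang's paper \cite{W}.

\begin{prob}\label{green}
Determine $K_{p,q}(X,L)$ when $X$ is a general curve and $L$ is a general $g^r_d$ on it.
\end{prob}

Throughout, $g\ge2$, $r\ge3$, and
$$h:=g-d+r\ge0,\qquad \rho:=g-(r+1)h=d-(h+1)r\ge0.$$
A \emph{general pair} $(X,L)$ is a general point of the unique component of $\cG^r_{g,d}$ that dominates $\mathcal{M}_g$ (see \cite{EH2} for uniqueness when $\rho=0$). Then $h^1(L)=h$. The case $h=0$ is that of a general line bundle of degree $d$. The case $h=1$ is that of $K_X(-D)$ with $D$ a general effective divisor.

Only the rows $q=1,2$ are unknown, and for $1\le p\le r$ we have (see Section 2)
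\begin{equation}\label{bp}
k_{p,1}-k_{p-1,2}=p\binom rp\Big(\frac{r+1}{p+1}-\frac dr\Big)+h\binom r{p-1}.
\end{equation}
So both numbers on the $p$-th diagonal of the Betti table are known as soon as the property
$$\GV(p):\qquad \min\{k_{p,1}(X,L),\,k_{p-1,2}(X,L)\}=0$$
holds. The resolution is called \emph{natural} if $\GV(p)$ holds for all $p$. The right side of (\ref{bp}) changes sign near $p=r^2/d$. One therefore hopes that $K_{p-1,2}$ vanishes below this value and $K_{p,1}$ above it.

Property $\GV(1)$ is the Maximal Rank Conjecture for quadrics. It was proved by Ballico and Ellia \cite{BE} for $h=0$ and by Jensen and Payne \cite{JP} in general, and Larson \cite{La} settled hypersurfaces of all degrees. For line bundles of large degree, $\GV(p)$ fails in a range of $p$ (see \cite[Section 2]{W}). In that setting the length of the linear strand is given by the gonality theorem of Ein and Lazarsfeld \cite{EL}, and Lee, Li and Park \cite{LLP} have computed the whole table of a general pair with $d\ge3g-3$.

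Much less is known about higher syzygies when $d<2g$. The sharp results concern curves with $d/r$ close to $2$. Voisin \cite{V1,V2} treated canonical curves, and a second proof is in \cite{AFPRW}. Farkas and Kemeny \cite{FK} proved the generic secant conjecture and found the resolutions in degrees $2g$ and $2g-2$ for odd $g$. When $d/r$ is larger, \cite{FK} for $h=0$ and \cite[Theorem 1.7]{W} for $h=1$ give $K_{p-1,2}=0$ for $p$ up to about $r-g/2$. This range is empty once $d\ge3r$. The same theorem of Wang gives $K_{p,1}=0$ for $p\ge\lfloor\frac{r+1}2\rfloor$ if $g\ge r+1$, a bound which does not improve as $d$ grows. Farkas \cite{F1,F2} conjectured that the resolution is pure when $\rho=0$ and $h+1$ divides $r+2$, and verified several cases.

Our main result gives bounds of the predicted size $r^2/d$, up to the rounding of $d/r$.

\begin{theorem}\label{main}
Let $(X,L)$ be a general pair in $\cG^r_{g,d}$.
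\begin{enumerate}
\item $K_{p,1}(X,L)=0$ for $\displaystyle p\ge\frac r{\lfloor d/r\rfloor}$.
\item If $h\le1$, then $K_{p-1,2}(X,L)=0$, and $L$ satisfies property $N_{p-1}$, for
$$1\le p\le\frac{r+h+3}{\lceil d/r\rceil}-2.$$
\item For arbitrary $h$ and for $p$ in the range of \textup{(b)},
\begin{equation}\label{bound}
k_{p-1,2}(X,L)\le\sum_{j\ge2}\binom hj\binom{r+1}{p+1-j}.
\end{equation}
\end{enumerate}
\end{theorem}

For $h\le1$ this leaves few diagonals undetermined.

\begin{corollary}\label{window}
Let $(X,L)$ be a general pair with $h\le1$, and put $m=\lfloor d/r\rfloor$. The number of $p$ for which $\GV(p)$ fails is
\begin{enumerate}
\item at most $2$, if $r$ divides $d$;
\item at most $3$, if $d\ge r^{3/2}$;
\item less than $3+\frac r{m(m+1)}$ in all cases.
\end{enumerate}
\end{corollary}

The curve lies on a quadric only if $d<\binom{r+1}2+h$, and otherwise $\GV(p)$ holds for all $p$. Part (b) applies to all but a fraction of about $2/\sqrt r$ of these degrees.

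When $d/r$ is close to $3$, $4$ or $5$, the two vanishing ranges can meet, and Problem \ref{green} is then solved completely.

\begin{theorem}\label{complete}
Let $h\le1$, and let $m\ge3$ and $q\ge1$ be integers such that
$$mq+m-3-h\le r\le mq+1,\qquad 1\le d-(m+1)r+m(q+1)\le h+3.$$
Then a general pair satisfies $K_{p-1,2}(X,L)=0$ for $p<q$ and $K_{p,1}(X,L)=0$ for $p\ge q$. In particular the resolution is natural in the following cases:
\begin{enumerate}
\item $h=1$ and $d=3r$, for every $r$;
\item $h=0$, $d=3r$ and $r\equiv0,1\pmod3$;
\item $d=4r$ and $r\equiv1\pmod4$; also $h=1$, $d=4r$ and $r\equiv0\pmod4$;
\item $h=1$, $d=5r$ and $r\equiv1\pmod5$.
\end{enumerate}
\end{theorem}

Case (a) is a general canonical curve of genus $2r+1$ projected from $r$ general points on it. To our knowledge, these are the first infinite families with $d\ge3r$ and with linear strands of unbounded length whose Betti tables have been determined.

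Taking hyperplane sections gives an application to the Minimal Resolution Conjecture of Lorenzini \cite{Lo}. For $n+1\le\gamma\le\binom{n+2}2$ general points in $\PP^n$, it asserts that $k_{p,1}\cdot k_{p-1,2}=0$ for all $p$. It is known to fail for certain $\gamma$ close to $n+\sqrt{2n}$ \cite{EPSW}.

\begin{corollary}\label{points}
The Minimal Resolution Conjecture holds for $3n+3$ general points in $\PP^n$ if $n\ge5$ and $n\not\equiv1\pmod3$. For $\gamma$ general points with $(n+1)^{3/2}\le\gamma\le\binom{n+2}2$ and $n\ge2$, we have $k_{p,1}\cdot k_{p-1,2}=0$ for all but at most three values of $p$.
\end{corollary}

These results do not settle Problem \ref{green} in full. We do not decide $\GV(p)$ on the diagonals left over, and for $h\ge2$ we only bound $k_{p-1,2}$. In particular we do not prove Farkas's conjecture.

The proof specializes to a rational curve with $g$ cusps, parametrized by Wronskians
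$$u\longmapsto\Wr(w_1,\dots,w_s,u).$$
Here $u$ runs through the polynomials of degree at most $n$, and $s+1$ is roughly $d/r$. Each $w_j$ is either a polynomial, or a rational function multiplied by $\exp(1/(x-x_j))$. The Koszul cohomology of a cuspidal curve is computed by a two-term de Rham complex on $\PP^1$. For our curves this complex has a filtration, and Hermite reciprocity turns each graded piece into a matrix of linear forms on a projective space. The cokernel of the matrix at a point is dual to the space of rational solutions of a first order differential equation. This space has dimension one for one piece. For all the others it is zero, because of the exponential factors. The ranks we need then follow from a Buchsbaum--Rim type resolution.

Several ingredients come from earlier work. The use of cuspidal curves is due to Eisenbud and Harris \cite{EH1}. If $s=1$ and $w_1$ is a polynomial, our curve is a hyperplane section of the tangent developable of a rational normal curve, and our argument becomes a version of the proof of the generic Green conjecture by Aprodu, Farkas, Papadima, Raicu and Weyman \cite{AFPRW}. The combination of Hermite reciprocity with a Buchsbaum--Rim type resolution is theirs; see also \cite{RS}. The piece without exponential factors is a matrix of linear relations among the coefficients of the $s$-th power of a binary form. The ideal of these coefficients is studied by Raicu, Sam, Weyman and Yang \cite{RSWY}. The link between Wronskians with exponential factors and line bundles on unibranch rational curves is familiar from integrable systems \cite{Wi}.

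The paper is arranged as follows. Section 2 recalls what is needed about general pairs and reduces the theorems to cuspidal curves. Section 3 expresses the Koszul cohomology of such a curve through a de Rham complex. The curves are constructed in Section 4, and the graded pieces of their complexes are studied in Section 5. Section 6 contains the proofs of the results above. The appendix proves a lemma on matrices of linear forms.

\section{Koszul cohomology of general curves}

For a base point free linear series $(L,V)$ on an integral curve, let $M$ be the kernel of $V\otimes\cO\to L$. There are exact sequences
\begin{equation}\label{wedge}
0\longrightarrow\wedge^kM\longrightarrow\wedge^kV\otimes\cO\longrightarrow\wedge^{k-1}M\otimes L\longrightarrow0.
\end{equation}

Let $(X,L)$ be a general pair. By the Gieseker--Petri theorem, $H^1(L^2)=0$, $K_{p,q}=0$ for $q\ge4$, and $K_{p,3}=0$ for $p\ne r-1$; see \cite[Proposition 2.1]{W} and its proof. Thus, for $p<r$, property $N_{p-1}$ amounts to the vanishing of $K_{0,2},\dots,K_{p-1,2}$. By (\ref{wedge}), the map
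$$H^1(\wedge^pM\otimes L)\longrightarrow\wedge^pV\otimes H^1(L)$$
has kernel $K_{p-1,2}$ and cokernel $H^1(\wedge^{p-1}M\otimes L^2)=K_{p-2,3}$. Also $K_{p,1}=H^0(\wedge^pM\otimes L)/\wedge^{p+1}V$. Hence for $1\le p\le r$,
\begin{equation}\label{h0h1}
\begin{aligned}
h^0(\wedge^pM\otimes L)&=k_{p,1}+\binom{r+1}{p+1},\\
h^1(\wedge^pM\otimes L)&=k_{p-1,2}+h\binom{r+1}{p}.
\end{aligned}
\end{equation}
Riemann--Roch now gives (\ref{bp}). Since $\wedge^rM\otimes L=\cO_X$, we also see that $K_{p,1}=0$ for $p\ge r$.

Let $f:\PP^1\to\PP^r$ be a nondegenerate map of degree $d$, given by a linear series $(L,V)$. Suppose that $df$ vanishes on a set $Z$ of $g$ distinct points. Let $X_0$ be the curve with the same underlying space as $\PP^1$ whose regular functions are those with derivative zero on $Z$. It has $g$ ordinary cusps and arithmetic genus $g$. The map $f$ factors through $X_0$, and so defines a base point free $g^r_d$ $(L_0,V)$ on $X_0$, possibly incomplete. We write $M_0$ for its kernel bundle.

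\begin{lemma}[Eisenbud--Harris \cite{EH1}]\label{smoothing}
The triple $(X_0,L_0,V)$ deforms to a $g^r_d$ on a general curve of genus $g$.
\end{lemma}

\begin{proof}
We recall the argument. The singularities of $X_0$ are planar, so $X_0$ has a versal deformation over a smooth base $B$, and the general fiber is a general curve. The relative space of $g^r_d$'s is determinantal, and each of its components has dimension at least $\dim B+\rho$.

A base point free $g^r_d$ on $X_0$ is determined by its pullback to $\PP^1$. The Wronskian of the pullback has degree $(r+1)(d-r)$ and vanishes to order at least $r$ at each point of $Z$. The Wronski map on the Grassmannian is finite. So such series form a family of dimension at most $(r+1)(d-r)-gr=\rho$. Therefore every component through $(X_0,L_0,V)$ dominates $B$.
\end{proof}

Consider the space of Koszul cycles
$$\mathsf{Z}_p(f)=\Ker\big(\wedge^pV\otimes V\longrightarrow\wedge^{p-1}V\otimes H^0(\PP^1,L^2)\big).$$
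It does not depend on $Z$, and
\begin{equation}\label{cycles}
\wedge^{p+1}V\subset\mathsf{Z}_p(f)\subset H^0(X_0,\wedge^pM_0\otimes L_0).
\end{equation}

\begin{prop}\label{criterion}
Let $f$ and $Z$ be as above, with $h=g-d+r\ge0$. Let $(X,L)$ be a general pair in $\cG^r_{g,d}$, and let $1\le p\le r$.
\begin{enumerate}
\item If $\mathsf{Z}_p(f)=\wedge^{p+1}V$, then $K_{p,1}(X,L)=0$.
\item $k_{p-1,2}(X,L)\le h^1(X_0,\wedge^pM_0\otimes L_0)-h\binom{r+1}p$.
\end{enumerate}
\end{prop}

\begin{proof}
In a family of base point free linear series, the dimension of the space of Koszul cycles in $\wedge^pV\otimes V$ is upper semicontinuous, and so is $h^1(\wedge^pM\otimes L)$. Apply Lemma \ref{smoothing} and (\ref{h0h1}).
\end{proof}

\section{Koszul cohomology of the central fiber}

Keep $f$, $Z$ and $X_0$ as in Section 2, and write $\Omega=\Omega_{\PP^1}$. On $\PP^1$ we have vector bundles of ranks $r$ and $r+1$,
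$$M=\Ker(V\otimes\cO\to L)\ \subset\ M'=\Ker(V\otimes\cO\to L|_Z).$$
Differentiation of $V$-valued functions induces an $\cO$-linear map $M\to L\otimes\Omega$. This is the codifferential of $f$, twisted by $L$. Hence
\begin{equation}\label{ramified}
df\text{ vanishes on }Z\quad\Longleftrightarrow\quad d(M)\subset M'\otimes\Omega.
\end{equation}
By the Leibniz rule we get, for each $k$, a complex in degrees $0$ and $1$,
$$\cK=\big[\wedge^kM\xrightarrow{\ d\ }\wedge^kM'\otimes\Omega\big].$$
We regard it as a complex of sheaves of vector spaces in the Zariski topology.

\begin{prop}\label{derham}
For $1\le k\le r$,
\begin{align*}
\dim\HH^1(\cK)&=h^0(X_0,\wedge^{k-1}M_0\otimes L_0)-\binom{r+1}k,\\
\dim\HH^2(\cK)&=h^1(X_0,\wedge^{k-1}M_0\otimes L_0)+\binom{r+1}k.
\end{align*}
\end{prop}

\begin{proof}
We first check that
$$\cK_0=\big[\wedge^kM_0\xrightarrow{\ d\ }\wedge^kV\otimes\Omega(-Z)\big]$$
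is a subcomplex of $\cK$ with acyclic quotient. The two complexes agree away from $Z$. At $z\in Z$ choose a local coordinate $y$, a frame $v_1,\dots,v_r$ of $M_0$, and a vector $v_0\in V$ outside the fiber $M|_z$. Then $v_1,\dots,v_r$ is a frame of $M$, and $yv_0,v_1,\dots,v_r$ is a frame of $M'$. So
$$\wedge^kM'=\wedge^kM+y\,(\wedge^kV\otimes\cO)$$
near $z$. The quotient $\cK/\cK_0$ at $z$ is therefore $y\cdot\wedge^kM|_z\to\wedge^kM|_z\cdot dy$. This map is an isomorphism.

In the same way, $\mathcal{D}=[\cO_{X_0}\to\Omega(-Z)]$ is quasi-isomorphic to the de Rham complex of $\PP^1$. Its hypercohomology is thus $\mathbb{C},0,\mathbb{C}$ in degrees $0,1,2$. By (\ref{wedge}) on $X_0$ there is an exact sequence of complexes
$$0\longrightarrow\cK_0\longrightarrow\wedge^kV\otimes\mathcal{D}\longrightarrow\wedge^{k-1}M_0\otimes L_0\longrightarrow0,$$
with the last term in degree $0$. It yields exact sequences
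$$\wedge^kV\to H^0(\wedge^{k-1}M_0\otimes L_0)\to\HH^1(\cK)\to0,$$
$$0\to H^1(\wedge^{k-1}M_0\otimes L_0)\to\HH^2(\cK)\to\wedge^kV\to0.$$
The first arrow is injective by (\ref{cycles}).
\end{proof}

\section{Construction of the central fiber}

Fix integers $m\ge2$, $n$, $t$ and $c_1,\dots,c_t$, and put $s=m-1$. We assume
\begin{equation}\label{data}
0\le t\le s\le n,\qquad n+c_j-m+2\ge j-1\quad(1\le j\le t).
\end{equation}
Let $U=H^0(\PP^1,\cO(n))$, and let $x$ be an affine coordinate. Choose distinct points $x_1,\dots,x_t\in\mathbb{A}^1$, and set
$$\theta_j=\frac1{x-x_j},\qquad Y=\PP^1\smallsetminus\{x_1,\dots,x_t\}.$$
We choose holomorphic sections $w_1,\dots,w_s$ of $\cO(n)$ over $Y$ as follows. For $j\le t$,
$$w_j=\exp(\theta_j)\,\varphi_j,\qquad\varphi_j\in H^0\big(\cO(n)\otimes\cO((c_j-m+2)x_j)\big)\text{ general}.$$
For $j>t$, the section $w_j$ is a general element of $U$. Let $W_0\subset U$ be the span of $w_{t+1},\dots,w_s$, and put $V=U/W_0$.

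\begin{lemma}\label{generic}
For $j\le t$, the Wronskian of the sections $w_l$ with $l\ne j$ does not vanish at $x_j$. The Wronskian $\Wr(w_1,\dots,w_s)$ has only simple zeros on $Y$, and the $s$-jets of $w_1,\dots,w_s$ are independent at every point of $Y$.
\end{lemma}

\begin{proof}
By (\ref{data}), the space from which $w_l$ is chosen realizes every $(l-1)$-jet at every point other than $x_l$. The first claim follows by choosing the sections one at a time.

Both $\Wr(w_1,\dots,w_l)$ and its derivative are maximal minors of the matrix of $l$-jets of $w_1,\dots,w_l$. So if this Wronskian has only simple zeros on $Y$, those $l$-jets are independent everywhere on $Y$. If $l<s$, the Wronskians $\Wr(w_1,\dots,w_{l+1})$ with $w_{l+1}$ varying then have no common zero on $Y$. After removal of their common exponential factor they form an algebraic linear system. By Bertini's theorem its general member has simple zeros on $Y$. We conclude by induction on $l$, starting from $l=0$.
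\end{proof}

Let $\cJ^q$ be the bundle of $q$-jets of sections of $\cO(n)$. It has rank $q+1$ and degree $(q+1)(n-q)$. For $j\le t$, dividing the $q$-jet of $w_j$ by $\exp(\theta_j)$ gives a rational section $\sigma_j^q$ of $\cJ^q$, regular away from $x_j$. In a local coordinate and trivialization,
$$\sigma_j^q=\big(\varphi_j,\ (\partial+\theta_j')\varphi_j,\ \dots,\ (\partial+\theta_j')^q\varphi_j\big).$$
At $x_j$ the entry $(\partial+\theta_j')^l\varphi_j$ has order exactly $m-2-c_j-2l$. Put
$$\ell_j=\cO(-(m+c_j)x_j),\qquad\ell_j'=\ell_j(2x_j).$$
Multiplication by $\sigma_j^s$ and by $\sigma_j^{s-1}$ defines maps $\ell_j\to\cJ^s$ and $\ell_j'\to\cJ^{s-1}$. On the fiber at $x_j$, the image of each map is the last coordinate axis.

Now set
$$\cU=(U\otimes\cO)\oplus\bigoplus_{j\le t}\ell_j\ \subset\ \cU'=(U\otimes\cO)\oplus\bigoplus_{j\le t}\ell_j'.$$
The maps just defined, together with the usual jet maps on $U$, give
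$$\ev:\cU\to\cJ^s,\qquad\ev':\cU'\to\cJ^{s-1}.$$
Both are already surjective on $U\otimes\cO$, because $n\ge s$. Define $\nabla:\cU\to\cU'\otimes\Omega$ to be $d$ on $U\otimes\cO$, and $d-d\theta_j$ on $\ell_j$. If a local section $\xi$ has $\ev(\xi)=(y_0,\dots,y_s)$, then a direct computation on each summand gives
\begin{equation}\label{spencer}
\ev'(\nabla\xi)=(y_0'-y_1,\ \dots,\ y_{s-1}'-y_s)\,dx.
\end{equation}
Finally, let $\pi$ denote the projections of $\cU$ and $\cU'$ onto $V\otimes\cO$. They satisfy $\pi\nabla=d\pi$.

\begin{prop}\label{curve}
Put
$$r=n-s+t,\qquad d=mr+\sum_{j\le t}c_j.$$
There is a nondegenerate map $f:\PP^1\to\PP^r$ of degree $d$, given by a linear series $(L,V)$, whose differential vanishes on a set $Z$ of $d-r+s-t$ distinct points. Moreover $\pi$ induces isomorphisms
$$\Ker(\ev)\cong M,\qquad\Ker(\ev')\cong M',$$
under which $\nabla$ corresponds to $d$.
\end{prop}

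\begin{proof}
Let $\cW\subset\cU$ and $\cW'\subset\cU'$ be the kernels of $\pi$. They have rank $s$. By Lemma \ref{generic} and the description of the fibers at the $x_j$, the map $\cW\to\cJ^s$ is injective on every fiber. For the same reasons, $\cW'\to\cJ^{s-1}$ is an isomorphism at each $x_j$, and its determinant has only simple zeros. Let $Z\subset Y$ be the set of these zeros.

The quotient $L=\cJ^s/\cW$ is a line bundle generated by $V$. The sheaf $\cJ^{s-1}/\cW'$ has length one at each point of $Z$, and over $Y$ it is a quotient of $L$. So it equals $L|_Z$. This gives the two isomorphisms. By (\ref{spencer}) we have $d(M)\subset M'\otimes\Omega$, so the map $f$ defined by $V\otimes\cO\to L$ has $df=0$ on $Z$, by (\ref{ramified}).

If $u\in U$ gives the zero section of $L$, then $\Wr(w_1,\dots,w_s,u)=0$. Hence $u$ is a linear combination of the $w_j$. For $j\le t$, only $w_j$ has an essential singularity at $x_j$, so $u\in W_0$. Thus $f$ is nondegenerate, and $\dim V=n+1-(s-t)=r+1$. Lastly,
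\begin{align*}
\deg L&=m(n-s)+\sum_{j\le t}(m+c_j)=mr+\sum_{j\le t}c_j,\\
|Z|&=s(n-s+1)+\sum_{j\le t}(m-2+c_j)=d-r+s-t.\qedhere
\end{align*}
\end{proof}

\section{The study of the graded pieces}

Let $f$ and $Z$ be as in Proposition \ref{curve}. Fix $k$ with $2\le k\le r$, and put
$$\delta=n+3-m(k+1).$$
For $I\subset\{1,\dots,t\}$ write $c_I=\sum_{j\in I}c_j$. In this section we prove the following statement about the complex $\cK$ of Section 3.

\begin{prop}\label{key}\leavevmode
\begin{enumerate}
\item If $\delta\ge0$ and $c_I\le\delta$ for all $I$, then $\dim\HH^2(\cK)\le\binom{n+1}k$.
\item Suppose $\delta\le2-m$. If $t=0$, or if $t=1$ and $c_1\ge\delta$, then $\HH^1(\cK)=0$.
\end{enumerate}
\end{prop}

Let $N_q\subset U\otimes\cO$ be the subbundle whose fiber at $z$ consists of the sections vanishing to order at least $q$ at $z$. Proposition \ref{curve} gives exact sequences
$$0\to N_m\to M\to\bigoplus_{j\le t}\ell_j\to0,\qquad0\to N_s\to M'\to\bigoplus_{j\le t}\ell_j'\to0.$$
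They are compatible with the inclusion $M\subset M'$ and with $\nabla$. So the induced filtrations on exterior powers define a filtration of $\cK$ by subcomplexes. The associated graded complex is the direct sum, over all $I$ with $|I|\le k$, of the complexes
$$\cK_I=\big[\ell_I\otimes\wedge^iN_m\xrightarrow{\ d-d\theta_I\ }\ell_I'\otimes\wedge^iN_s\otimes\Omega\big],\qquad i=k-|I|.$$
Here $\ell_I=\bigotimes_{j\in I}\ell_j$, $\ell'_I=\bigotimes_{j\in I}\ell'_j$ and $\theta_I=\sum_{j\in I}\theta_j$. In particular
\begin{equation}\label{sum}
\dim\HH^q(\cK)\le\sum_I\dim\HH^q(\cK_I).
\end{equation}

Fix $I$. Let $\PP^i$ be the space of nonzero binary forms $P$ of degree $i$ up to scalars, and let $S=\bigoplus S_e$ be its homogeneous coordinate ring. Hermite reciprocity is the isomorphism
$$\wedge^iU\cong S_{n-i+1},\qquad u_1\wedge\dots\wedge u_i\longmapsto\frac{\det(u_a(y_b))}{\prod_{a<b}(y_b-y_a)}.$$
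Indeed, the quotient is symmetric in $y_1,\dots,y_i$ and has degree at most $n-i+1$ in each of them. Such polynomials are exactly the forms of degree $n-i+1$ in the coefficients of $P=\prod(x-y_b)$.

Multiplying every $u_a$ by $z-x$ multiplies the image by the linear form $P\mapsto P(z)$. So the fiber of $\wedge^iN_q$ at $z$ is $P(z)^qS_{n-i+1-q}$. If we view $P$ as the tautological section of $S_1\otimes\cO_{\PP^1}(i)$, then multiplication by $P^q$ is an isomorphism
$$S_{n-i+1-q}\otimes\cO_{\PP^1}(-qi)\cong\wedge^iN_q.$$
With $e=n-i+1-s$, we obtain
$$\cK_I\cong\big[S_{e-1}\otimes\ell_I(-mi)\longrightarrow S_e\otimes\ell_I'(-si)\otimes\Omega\big].$$
The differential is
$$F\longmapsto D_PF:=P^{-s}(d-d\theta_I)(P^mF)=\big(PF'+mP'F-\theta_I'PF\big)\,dx.$$

The operator $D_P$ is \emph{linear} in $P$. For each fixed $P$ it maps $\ell_I(-mi)$ to $\ell_I'(-si)\otimes\Omega$, and so induces a linear map from
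$$A=H^1\big(\PP^1,\ell_I(-mi)\big)\quad\text{to}\quad B=H^1\big(\PP^1,\ell_I'(-si)\otimes\Omega\big).$$
Together these maps form a matrix of linear forms on $\PP^i$,
$$\alpha:A\otimes\cO_{\PP^i}(-1)\longrightarrow B\otimes\cO_{\PP^i}.$$
The map induced on $H^1$ by the differential of $\cK_I$ is the degree $e$ part
$$\alpha_e:A\otimes S_{e-1}\longrightarrow B\otimes S_e.$$
Therefore $\HH^2(\cK_I)=\Coker\alpha_e$. If the second term of $\cK_I$ has no sections, then also $\HH^1(\cK_I)=\Ker\alpha_e$.

\begin{lemma}\label{ode}
If $I\ne\emptyset$, then $\alpha$ is surjective. If $I=\emptyset$, then $\Coker\alpha\cong\cO_{\PP^k}(s)$.
\end{lemma}

\begin{proof}
By Serre duality, $B^\vee=H^0\big((\ell_I')^{-1}(si)\big)$ and $A^\vee=H^0\big(\ell_I^{-1}(mi)\otimes\Omega\big)$. For $u\in B^\vee$ put
$$D_P^\dagger u=\big(Pu'-sP'u+\theta_I'Pu\big)\,dx\ \in A^\vee.$$
Since $m-s=1$, we have $u\,D_PF+F\,D_P^\dagger u=d(PuF)$ for every rational section $F$ of $\ell_I(-mi)$. The right side has no residues. Hence the transpose of $\alpha$ at $P$ is $-D_P^\dagger$.

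For $P\ne0$, the local solutions of $D_P^\dagger u=0$ are the constant multiples of $P^s\exp(-\theta_I)$. If $I\ne\emptyset$, then $\theta_I$ is not constant, and no nonzero solution is rational. If $I=\emptyset$, the kernel of the transpose is the line spanned by $P^s$. These lines form a subbundle $\cO_{\PP^k}(-s)$ of $B^\vee\otimes\cO_{\PP^k}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Write $j=|I|$ and
$$a=mk+c_I-1,\qquad b=sk-j+c_I+1.$$
The line bundles defining $A$ and $B$ have degrees $-a-1$ and $-b-1$. So $\dim A=\max(a,0)$ and $\dim B=\max(b,0)$. From the definition of $\delta$ we find
\begin{equation}\label{numerics}
e=\delta+sk+j-1,\qquad e-b=\delta-c_I+2j-2,\qquad a-b=i+2j-2.
\end{equation}
We apply Lemma \ref{BR} of the appendix, which Lemma \ref{ode} allows us to do.

(a) Here $e\ge1$ for every $I$. If $I\ne\emptyset$, then $e\ge b$ by (\ref{numerics}). So $\alpha_e$ is surjective, and $\HH^2(\cK_I)=0$. If $I=\emptyset$, then $e\ge b-2$, so
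$$\dim\HH^2(\cK_\emptyset)\le\dim S_{e+s}=\dim\wedge^kU=\binom{n+1}k.$$
Now use (\ref{sum}).

(b) For $I=\emptyset$, (\ref{numerics}) gives $a=b+i-2$ and $e\le b-s-1$. For $I=\{1\}$ it gives $a=b+i$ and $e\le b$. If $e<0$, the complex $\cK_I$ is zero. If $e\ge0$, then $b\ge0$, so the second term of $\cK_I$ has no sections and $\HH^1(\cK_I)=\Ker\alpha_e$. This kernel is trivially zero for $e=0$, and it is zero by Lemma \ref{BR} for $e\ge1$. Again use (\ref{sum}).
\end{proof}

\section{Applications to general pairs}

We first prove two statements slightly more precise than Theorem \ref{main}. In both, $(X,L)$ is a general pair in $\cG^r_{g,d}$, and $m\ge2$ and $p\ge1$ are integers.

\begin{theorem}\label{rowtwo}
Suppose that $\delta:=r+h+3-m(p+2)\ge0$, and that one of the following holds:
\begin{enumerate}
\item $h\le m-2$ and $(m-1)r\le d\le mr+\delta$;
\item $h=m-1$ and $d=mr$.
\end{enumerate}
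Then the bound \textup{(\ref{bound})} holds. In particular $K_{p-1,2}(X,L)=0$ if $h\le1$.
\end{theorem}

\begin{proof}
Take $n=r+h$, $t=m-1-h$ and $k=p+1$. Then $\delta$ has the same meaning as in Section 5. From $\delta\ge0$ we get $n\ge3m-3$ and $r\ge mk-2\ge k$.

We need integers $c_1,\dots,c_t$ with sum $d-mr$ which satisfy $c_I\le\delta$ for all $I$ and also (\ref{data}), that is,
$$c_j\ge j+m-3-n.$$
These lower bounds are negative. In case (b) we have $t=0$ and there is nothing to choose. In case (a) with $d\ge mr$, take $c_1=d-mr$ and $c_j=0$ for $j>1$. In case (a) with $d<mr$ we can take all $c_j\le0$, provided the sum of the lower bounds is at most $-r$. For $t=1$ this sum is $m-2-n=-r$. For $t\ge2$ it is at most $2m-3-2n\le-n\le-r$.

Proposition \ref{curve} now gives a map of degree $d$ to $\PP^r$ with $|Z|=d-r+h=g$. By Propositions \ref{criterion}(b), \ref{derham} and \ref{key}(a),
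$$k_{p-1,2}(X,L)\le\binom{r+1+h}{p+1}-\binom{r+1}{p+1}-h\binom{r+1}p.$$
By Vandermonde's identity this is (\ref{bound}).
\end{proof}

\begin{theorem}\label{rowone}
We have $K_{p,1}(X,L)=0$ in each of the following cases:
\begin{enumerate}
\item $h\le m-2$, $r\le mp+1$, $d\ge(m-1)r$ and $d\ge(m+1)r-m(p+1)+1$;
\item $h=m-1$ and $r\le mp$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume $p<r$. Put $k=p+1$.

(a) Take $t=1$, $n=r+m-2$ and $c_1=d-mr$. Condition (\ref{data}) holds because $d\ge(m-1)r$. We have $\delta=r+1-m(p+1)$, so the hypotheses give $\delta\le2-m$ and $c_1\ge\delta$. By Propositions \ref{key}(b) and \ref{derham} and by (\ref{cycles}), the map $f$ of Proposition \ref{curve} satisfies $\mathsf{Z}_p(f)=\wedge^{p+1}V$. This map has degree $d$, and its differential vanishes at $d-r+m-2\ge g$ points. Choose $g$ of these points and apply Proposition \ref{criterion}(a).

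(b) Take $t=0$ and $n=r+m-1$. Then $\delta=r+2-m(p+1)\le2-m$. The same argument gives the vanishing in degree $mr$ and genus $(m-1)(r+1)$, which is the case $\rho=0$. By \cite[Theorem 1.3(a)]{W}, if $K_{p,1}$ vanishes for a general pair in $\cG^r_{g,d}$, then it vanishes for a general pair in $\cG^r_{g+1,d+1}$. This step keeps $h$ fixed and raises $\rho$ by one, so the result follows by induction on $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Recall that $\rho\ge0$ means $h+1\le d/r$.

For (a), put $m=\lfloor d/r\rfloor$, so that $h\le m-1$ and $r\le mp$. If $m=1$, then $p\ge r$, and the vanishing was noted in Section 2. If $m\ge2$, Theorem \ref{rowone} applies, because $(m+1)r-m(p+1)+1\le mr\le d$.

For (b) and (c), put $m=\lceil d/r\rceil$. Then $m\ge2$ and $h\le m-1$, and $h=m-1$ forces $d=mr$. The condition on $p$ says that $\delta\ge0$, so Theorem \ref{rowtwo} applies. Property $N_{p-1}$ follows as explained in Section 2.
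\end{proof}

\begin{proof}[Proof of Corollary \ref{window}]
By Theorem \ref{main}, $\GV(p)$ can fail only for $p$ in an open interval of length
$$\lambda=2+\frac r{\lfloor d/r\rfloor}-\frac{r+h+3}{\lceil d/r\rceil}.$$
Such an interval contains fewer than $\lambda+1$ integers. If $r$ divides $d$, then $\lambda<2$. Otherwise
$$\lambda\le2+\frac{r-3m}{m(m+1)}.$$
This proves (a) and (c). If $d\ge r^{3/2}$, then $r<(m+1)^2$. Hence $r-3m<m(m+1)$ and $\lambda<3$, which proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{complete}]
We have $h\le m-2$. The lower bounds on $r$ and $d$ give $d\ge mr-h-2\ge(m-1)r$. So Theorem \ref{rowone}(a) applies to every $p\ge q$. For $1\le p\le q-1$ we have
$$\delta\ge r+h+3-m(q+1)\ge\max\{0,\ d-mr\},$$
so Theorem \ref{rowtwo}(a) applies. Finally, when $r$ satisfies the first condition of the theorem, $d=mr$ satisfies the second. Taking $m=3,4,5$ gives the listed cases.
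\end{proof}

\begin{proof}[Proof of Corollary \ref{points}]
Let $\gamma$ be the number of points. Take a general pair with $h=0$, $r=n+1$ and $d=\gamma$. In both statements $d\le\binom{r+1}2$, which says that $h^0(L^2)\le\dim\Sym^2V$. By \cite{BE,JP} and Section 2, the curve is projectively normal. Its general hyperplane section consists of $\gamma$ points in $\PP^n$ and has the same Betti numbers. Since $H^1(L)=0$, the Hilbert function of these points is $1,n+1,\gamma,\gamma,\dots$, which is that of general points. Betti numbers are upper semicontinuous when the Hilbert function is constant. The two statements now follow from Theorem \ref{complete}(b) and Corollary \ref{window}(b).
\end{proof}

\begin{remark}
Farkas's conjecture concerns the case $\rho=0$ and $r+2=(h+1)(p+1)$, and predicts that $k_{p-1,2}=0$. This is the boundary case $\delta=0$ of Theorem \ref{rowtwo}(b). For $h=2$ the theorem gives only $k_{p-1,2}\le\binom{r+1}{p-1}$. The loss comes from the piece $\cK_\emptyset$, where we obtain $\wedge^kU$, while vanishing would require a space of the size of $\wedge^kV\oplus(W_0\otimes\wedge^{k-1}V)$. The two have the same dimension when $\dim W_0=h\le1$.
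\end{remark}

\section{Appendix}

Here we prove the lemma used in Section 5. Part (a) is the classical regularity bound from the Buchsbaum--Rim complex. For $s=1$, the first half of part (b) is essentially the vanishing theorem for Koszul modules in \cite{AFPRW}.

Let $A$ and $B$ be vector spaces of dimensions $a$ and $b$. Let $\alpha:A\otimes\cO(-1)\to B\otimes\cO$ be a map of sheaves on $\PP^i$, and for $e\ge1$ let $\alpha_e:A\otimes S_{e-1}\to B\otimes S_e$ be the induced map.

\begin{lemma}\label{BR}\leavevmode
\begin{enumerate}
\item Suppose that $\alpha$ is surjective. If $e\ge b$, then $\alpha_e$ is surjective. If $a\le b+i$ and $e\le b$, then $\alpha_e$ is injective.
\item Suppose that $\Coker\alpha\cong\cO(s)$ with $s\ge1$. If $e\ge b-2$, then $\dim\Coker\alpha_e\le\dim S_{e+s}$. If $a\le b+i-2$ and $e\le b-s-1$, then $\alpha_e$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
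The kernel $E$ of $A\otimes\cO\to B\otimes\cO(1)$ is a vector bundle. Its rank $v$ and its degree $-c$ are
$$(v,c)=(a-b,\ b)\ \text{ in case (a)},\qquad(v,c)=(a-b+1,\ b-s-1)\ \text{ in case (b)}.$$
We have $\Ker\alpha_e=H^0(E(e-1))$. If $H^1(E(e-1))=0$, then $\Coker\alpha_e$ injects into $H^0\big((\Coker\alpha)(e)\big)$. So it suffices to prove that these two groups vanish under the respective hypotheses. This is clear if $i=0$ or $v=0$, and we exclude those cases.

The dual bundle $E^\vee$ has the resolution
$$0\longrightarrow\cO(-s-1)\longrightarrow B^\vee\otimes\cO(-1)\longrightarrow A^\vee\otimes\cO,$$
where the term $\cO(-s-1)$ is omitted in case (a). The resolution is locally split and we are in characteristic zero. So its $(v-1)$-st exterior power resolves $\wedge^{v-1}E^\vee\cong E(c)$. Thus $E(e-1)$ has a resolution whose term in homological degree $q$ is
\begin{align*}
E_q={}&\wedge^{v-1-q}A^\vee\otimes\Sym^qB^\vee\otimes\cO(e-1-c-q)\\
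&\oplus\ \wedge^{v-q}A^\vee\otimes\Sym^{q-2}B^\vee\otimes\cO(e-c-q-s),
\end{align*}
the second summand being present only in case (b).

The group $H^1(E(e-1))$ vanishes if $H^{q+1}(E_q)=0$ for all $q\ge0$. Only $q=i-1$ needs checking, and there it suffices that all twists be at least $-i$. In case (a) this means $e\ge c=b$. In case (b) it means $e\ge c+s-1=b-2$.

The group $H^0(E(e-1))$ vanishes if $H^q(E_q)=0$ for all $q\ge0$. The resolution has length at most $v-1$ in case (a) and at most $v$ in case (b). By the hypothesis on $a$, the length is at most $i-1$ in both cases. So only $q=0$ needs checking, and $H^0(E_0)=0$ when $e\le c$.
\end{proof}

\end{document}
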